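\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\overline{\mathbb Q}_p}
\newcommand{\co}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\SL}{\mathrm{SL}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{BigThm}{Theorem}
\newtheorem{BigCor}[BigThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
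\newtheorem{Hyp}[Thm]{Hypothesis}

\numberwithin{equation}{section}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\title{Selmer Groups of Hecke Characters of Weight Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a CM field, $p$ a prime, and $\chi$ the $p$-adic Galois character attached to an
algebraic Hecke character of $K$ of weight zero. We prove that the Bloch--Kato Selmer group
$H^1_f(K,\chi)$ vanishes. This gives the rank part of the Bloch--Kato conjecture for
$L(\chi,s)$ at $s=0$ and $s=1$. There is no restriction on $p$, and $\chi$ need not be critical
or conjugate self-dual. Using the intersections of CM points on a Shimura curve, we show that the
values of a Selmer class on Frobenius elements can be assembled into a holomorphic Hilbert
modular form. The shape of its Fourier expansion is incompatible with the semisimplicity of the
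space of cusp forms unless the class is zero.
\end{abstract}


\section{Introduction}


Let $K$ be a CM field with maximal totally real subfield $F$, and set $d=[F:\Q]$. We write
$\bar x$ for the conjugate of $x\in K$, $\Nm$ for the norm from $K$ to $F$, $\widehat K$ for the
finite adeles, and $\Gamma_K$ for the absolute Galois group. Fix a prime $p$ and an isomorphism
$\E\cong\C$. A continuous character $\chi:\Gamma_K\to\E^\times$ is \emph{algebraic} if
\begin{equation}\label{algebraic}
\chi(\rec(t))=\chi_0(t)\lambda(t_p),\qquad
\lambda(t)=\prod_{\sigma:K\to\E}\sigma(t)^{n_\sigma}
\end{equation}
for some integers $n_\sigma$ and some locally constant character $\chi_0$ of $\widehat K^\times$.
Here $\rec$ is the Artin map. These are the characters attached to algebraic Hecke characters.
We say that $\chi$ has \emph{weight zero} if $n_\sigma+n_{\bar\sigma}=0$ for all $\sigma$. In
that case let $r(\chi)$ be the number of pairs $\{\sigma,\bar\sigma\}$ with $n_\sigma=0$. The
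values of $L(\chi,s)$ at $s=0$ and $s=1$ are critical in Deligne's sense exactly when $r(\chi)=0$.

For a geometric $p$-adic representation $V$ of $\Gamma_K$, the Selmer group $H^1_f(K,V)$ consists
of the classes in $H^1(K,V)$ that are unramified away from $p$ and crystalline above $p$. Bloch
and Kato conjectured (see \cite{BK,FPR}) that
\begin{equation}\label{BK}
\dim H^1_f(K,V)-\dim H^0(K,V)=\ord_{s=0}L(V^\vee(1),s).
\end{equation}
The $L$-function of a unitary Hecke character does not vanish at $s=1$, so for $\chi$ of weight
zero the prediction is $H^1_f(K,\chi)=0$. If $\chi$ has finite order, this follows from the
finiteness of class groups.

Two methods have been available for characters of infinite order. When $K$ is imaginary quadratic
one has the Euler system of elliptic units; see Rubin \cite{Rubin} and Guo \cite{Guo}. For general
$K$ one can view the Selmer group of a character $\mu/\mu^c$ as part of the tangent space of the
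deformation ring of $\mathrm{Ind}_K^F\mu$, and apply Taylor--Wiles patching. This is the basis of
Hida's work \cite{Hida} on the anticyclotomic main conjecture for $p$-ordinary CM types. Newton
and Thorne \cite{NT,Thorne} dispensed with ordinarity and with residual hypotheses. Applied to CM
Hilbert modular forms, their results give the vanishing when $r(\chi)=0$ and
$K\not\subset F(\mu_{p^\infty})$. The recent theorem of A'Campo, Hevesi, Thorne and Whitmore
\cite{AHTW} on adjoint Selmer groups no longer requires self-duality, but it still requires
distinct Hodge--Tate weights. For $\mathrm{Ind}_K^F\mu$ this means $r(\mu/\mu^c)=0$. None of these
results covers the non-critical characters of infinite order, which exist for every $K$ with
$d>1$. In this paper we prove the prediction for all characters of weight zero.

\begin{BigThm}\label{main}
Let $K$ be a CM field, $p$ a prime, and $\chi:\Gamma_K\to\E^\times$ an algebraic character of
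weight zero. Then
$$
H^1_f(K,\chi)=0.
$$
\end{BigThm}

Theorem \ref{main} is proved in Section \ref{ss:proof}. By global duality it implies (\ref{BK}) at
the other edge of the critical strip, where the order of vanishing can be as large as $d$.

\begin{BigThm}\label{dual}
If $\chi$ is as in Theorem \ref{main} and $\chi\ne1$, then
$$
\dim H^1_f(K,\chi^{-1}(1))=r(\chi)=\ord_{s=0}L(\chi,s).
$$
\end{BigThm}

Here is an outline of the proof of Theorem \ref{main}. After enlarging $F$ we may assume that
$K/F$ is unramified at all finite primes and split above $p$, and that $\chi_0(t)=\psi(t/\bar t)$
for an unramified Hecke character $\psi$ of infinity type $(z/|z|)^k$. Then $\chi$ is trivial on
the decomposition group of every prime $v$ of $F$ inert in $K$. A class $\xi\in H^1_f(K,\chi)$
therefore has a value $\ell_v=\xi(\Frob_v)$ at each such prime, and it suffices to show that almost
all $\ell_v$ vanish.

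On a Shimura curve over $F$ we define two CM cycles $Z$ and $Y$ with coefficients in a local system.
The Galois group acts on $Z$ through $\chi$ and fixes $Y$. For suitable Hecke operators $\varphi_a$,
indexed by totally positive $a\in\co_F$, the weighted sum of local intersection numbers has the shape
$$
a^k\sum_{v\text{ inert}}\ell_v\,(Z\cdot\varphi_aY)_v
=\sum_{\alpha+\beta=a}A(\alpha)\,b(\beta),
$$
up to a constant factor and congruence conditions on $\alpha$ and $\beta$. The $b(\beta)$ are the
coefficients of a theta series, and each $A(\alpha)$ is a multiple of a single $\ell_v$, with $v$
determined by $\alpha$. Every linear relation among the $\varphi_a$ on cusp forms produces a class in
$H^1(K,\chi^{-1}(1))$ whose ramification is given by these intersection numbers. Pairing such classes
with $\xi$ shows that the left side is the $a$-th coefficient of a cusp form of weight $2k+2$. We then
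divide by the theta series and find that
$$
\Xi=\sum_\alpha A(\alpha)q^\alpha
$$
is a holomorphic Hilbert modular form of weight $k+1$. No index $\alpha$ occurring in $\Xi$ is exactly
divisible by two large inert primes. Decomposing the cuspidal part of $\Xi$ into irreducible
representations, we conclude that no index is exactly divisible by even one large inert prime, and this
forces $\ell_v=0$. The form $\Xi$ has partial weight one when $\chi$ is not critical. This causes no
difficulty, because the geometry takes place in the cohomological weight $2k+2$.

Several of the ingredients are due to others. Pairing a Selmer class with geometrically constructed
ramified classes is the method of Kolyvagin \cite{Kolyvagin} and, in weight zero, of Flach
\cite{Flach}. The sum $\sum\ell_v(\,\cdot\,)_v$ is modeled on the $p$-adic height of Heegner cycles
\cite{Nekovar}. The local multiplicities are those of Gross and Zagier \cite{GZ}, as extended to
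Shimura curves in \cite{Zhang,YZZ,YZ}, and we avoid self-intersections by a choice of test function as
in \cite{YZZ}. Howard and Yang \cite{HY} treat the individual terms of such an intersection formula,
each supported at one prime, as Fourier coefficients in their own right, as we do with the $A(\alpha)$.
Division by theta series goes back to Borcherds \cite{Borcherds}, and Ehlen \cite{Ehlen} used the
related seesaw identity to connect CM values with weight one forms. Finally, Darmon, Lauder and Rotger
\cite{DLR} and Hsu \cite{Hsu} found that the coefficients of certain overconvergent generalized
eigenforms are values of a cocycle at inert primes. Our $\Xi$ has the same shape; the point here is
that for a Selmer class it is classical.

We end the introduction with some consequences for motives with complex multiplication.

\begin{BigCor}\label{motives}
Let $L_0$ be a totally real or CM field, let $L/L_0$ be a finite abelian extension, and let $p$ be any
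prime. Then $H^1_f(L,V)=0$ in each of the following cases.
\begin{enumerate}
\item
$V=H^{2i}(S_{\overline\Q},\Q_p(i))$ or $V=\End\, H^i(S_{\overline\Q},\Q_p)$, where $S$ is a product of
Fermat hypersurfaces and of absolutely simple abelian varieties over $L_0$ having complex multiplication
over $\overline\Q$.
\item
$V=\End(\mathrm{Ind}_K^{L_0}\mu)$, where $L_0$ is totally real, $K/L_0$ is a CM quadratic extension, and
$\mu$ is any algebraic character of $\Gamma_K$.
\end{enumerate}
\end{BigCor}

For example, let $E_1$ and $E_2$ be elliptic curves over $\Q$ with complex multiplication by different
fields. Then $\Hom(V_pE_1,V_pE_2)$ is induced from a character of a biquadratic field with $r(\chi)=1$.
For every $p$ we obtain
$$
H^1_f(\Q,\Hom(V_pE_1,V_pE_2))=0,\qquad \dim H^1_f(\Q,V_pE_1\otimes V_pE_2)=1 .
$$


\section{CM cycles on a Shimura curve}


The goal of this section is Theorem \ref{reciprocity}, a family of linear relations among the values of a
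Selmer class. Every sheaf or cohomology class with coefficients in $\E$ is understood to come from a finite
extension of $\Q_p$.


\subsection{Base change}


Let $\chi$ be algebraic of weight zero. Choose a CM type $\Phi$ such that $k_\sigma:=n_\sigma\ge0$ for all
$\sigma\in\Phi$, and identify $\Phi$ with the set of real places of $F$. We use the notation
$x^k=\prod_{\sigma\in\Phi}\sigma(x)^{k_\sigma}$ and $|x|^k=\prod_{\sigma\in\Phi}|\sigma(x)|^{k_\sigma}$, and
similarly $a^{k/2}$ for totally positive $a$. Thus $\lambda(t)=(t/\bar t)^k$.

\begin{Hyp}\label{hyp}\
\begin{enumerate}
\item
The degree $d$ is even and $K/F$ is unramified at all finite primes. Every prime of $F$ above $p$ splits in
$K$ and has a residue field with more than two elements.
\item
We have $k\ne0$, and there is an everywhere unramified Hecke character $\psi$ of $K$ with
$\psi_\infty(z)=(z/|z|)^k$ and $\chi_0(t)=\psi(t/\bar t)$ for all $t\in\widehat K^\times$.
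\end{enumerate}
\end{Hyp}

\begin{Lem}\label{base change}
It suffices to prove Theorem \ref{main} under Hypothesis \ref{hyp}.
\end{Lem}

\begin{proof}
Restriction to a finite extension is injective on $H^1_f$. If $k=0$ then $\chi$ becomes trivial over a number
field $L$, and $H^1_f(L,\E)=\Hom(\mathrm{Cl}(L),\E)=0$. So assume $k\neq0$. We may replace $F$ by any totally
real finite extension $F'$, and $K$ by $KF'$.

The restriction of $\chi_0$ to $\widehat F^\times$ is trivial on $F^\times$, so it cuts out a totally real
finite extension of $F$. After passing to this extension, $\chi_0\lambda_\infty$ is a character of the compact
quotient $C_K/C_F$ of idele class groups. The identity component $D_F$ of $C_F$ is torsion free, because $F$ is
totally real \cite[Chapter IX]{AT}. It follows that
$$
C_K/C_F\longrightarrow C_K/D_F,\qquad t\mapsto t/\bar t
$$
is injective. Indeed, if $x=t/\bar t$ lies in $D_F$ then $x=\bar x=x^{-1}$, so $x=1$ and $t\in C_F$. Extend
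$\chi_0\lambda_\infty$ along this map to a character $\psi$ of $C_K/D_F$. Then $\psi_\infty$ is trivial on the
totally positive elements of $F_\infty$ and $\psi_\infty(z/\bar z)=(z/\bar z)^k$, so
$\psi_\infty(z)=(z/|z|)^k$.

These properties of $\psi$ persist under further base change, with $\psi$ replaced by its composite with the
norm. By Krasner's lemma and weak approximation there is a totally real $F'$ of even degree whose completions
above finitely many given primes contain given finite extensions. A suitable choice makes $\psi$ unramified and
ensures (1).
\end{proof}

We assume Hypothesis \ref{hyp} until the end of Section \ref{ss:proof}. Viewed as a character of fractional
ideals, $\psi$ satisfies
\begin{equation}\label{psi}
\psi(x\co_K)=(\bar x/|x|)^k\qquad(x\in K^\times).
\end{equation}
For a fractional ideal $\mathfrak m$ of $F$ put $\rho(\mathfrak m)=\sum\psi(\fa)$, summed over the integral
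ideals $\fa$ of $K$ with $\Nm(\fa)=\mathfrak m$.

Fix a cocycle $\xi$ representing a class in $H^1_f(K,\chi)$. The words \emph{inert} and \emph{split} always
refer to primes of $F$ and the extension $K/F$. For each inert $v$ fix an embedding
$\overline F\to\overline F_v$. By Hypothesis \ref{hyp} we have $v\nmid p$, and $\chi$ is trivial on
$\Gamma_{K_v}$. So $\xi$ restricts to an unramified homomorphism on $\Gamma_{K_v}$, and we let $\ell_v\in\E$ be
its value on Frobenius.

\begin{Lem}\label{chebotarev}
If $\ell_v=0$ for all but finitely many inert $v$, then the class of $\xi$ is zero.
\end{Lem}

\begin{proof}
If $\ell_v=0$ then $\xi$ vanishes on every decomposition group of $\Gamma_K$ above $v$. By the Chebotarev density
theorem and continuity, $\xi(g^2)=0$ for all $g\in\Gamma_F\smallsetminus\Gamma_K$. Let $c\in\Gamma_F$ be a complex
conjugation and write $g^c=cgc$. Then
$$
0=\xi((gc)^2)=\xi(g)+\chi(g)\xi(g^c)\qquad(g\in\Gamma_K).
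$$
As $\chi(g^c)=\chi(g)^{-1}$, the kernel of $\chi$ is stable under $c$. Comparing the above relations for $ng$ and
$g$, with $n\in\ker\chi$, gives $\xi(n)+\chi(g)\xi(n^c)=0$ for every $g$. Since $\chi$ is not constant, $\xi$
vanishes on $\ker\chi$. Hence its class comes from $H^1(\Gamma_K/\ker\chi,\chi)$. This group is zero, because
$\Gamma_K/\ker\chi$ is abelian and $\chi\ne1$.
\end{proof}


\subsection{CM cycles}


Choose an inert prime $\fr$. Choose also a split prime $w\nmid2p$ such that $\chi$ is nontrivial on the
decomposition group of one, and hence both, of the primes of $K$ above $w$. Put $\fn=pw\fr$.

Let $B$ be a quaternion algebra over $F$ ramified exactly at $\fr$ and at all real places but one, and let $\nu$
be the reduced norm. Embed $K$ in $B$, write $B=K\oplus Kj$ with $jx=\bar xj$ for $x\in K$, and choose a maximal
order $\co_B\supset\co_K$. Consider the algebraic groups $G=B^\times/F^\times$ and $T=K^\times/F^\times$ over $F$.
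The function
$$
\zeta(x)=\nu(x_2j)/\nu(x),\qquad x=x_1+x_2j
$$
on $G$ is $T$-bi-invariant, is invariant under inversion, and vanishes on $T$.

Let $U^0_v$ be the image of $\co_{B,v}^\times$ in $G(F_v)$. We use levels $U=\prod U_v$ with $U_v=U_v^0$ for
$v\ne w$, and with $U_w$ a torsion free open normal subgroup of $U_w^0$. In particular $T(F)\cap U=1$. Let $X$ be
the Shimura curve over $F$ with complex points
$$
X(\C)=G(F)\backslash(\C\smallsetminus\R)\times G(\widehat F)/U ,
$$
and write $\overline X=X_{\overline F}$.

For each $\sigma\in\Phi$ identify $B\otimes_{F,\sigma}\E$ with $M_2(\E)$ in such a way that $x\in K$ becomes
$\mathrm{diag}(\sigma(x),\sigma(\bar x))$. Then $G(F_p)$ acts on
$$
W=\bigotimes_{\sigma\in\Phi}\mathrm{Sym}^{2k_\sigma}\otimes{\det}^{-k_\sigma},
$$
preserving a nondegenerate symmetric form $\langle\ ,\ \rangle$. If $\mathsf x_\sigma,\mathsf y_\sigma$ is the
standard basis in the factor $\sigma$, put
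$$
e_0=\bigotimes(\mathsf x_\sigma\mathsf y_\sigma)^{k_\sigma},\qquad
e_1=\bigotimes\mathsf x_\sigma^{2k_\sigma}.
$$
The torus fixes $e_0$ and acts on $e_1$ by $\lambda$. Up to a scalar, pairing with $e_1$ extracts the coefficient
of $\bigotimes\mathsf y_\sigma^{2k_\sigma}$. Since $j$ is antidiagonal, we may scale the form so that
\begin{equation}\label{matrix coefficient}
\langle e_1,xe_0\rangle=\big(\bar x_1\bar x_2/\nu(x)\big)^k\qquad(x=x_1+x_2j\in B_p^\times).
\end{equation}

The representation $W$ of $U_p$ and the tower of curves of $p$-power level define a self-dual lisse sheaf $\V$ on
$X$. Over $\C$ its total space is $G(F)\backslash\big((\C\smallsetminus\R)\times G(\widehat F)/U\times W\big)$. The
class of $(z,g,e)$ corresponds to the point $[z,g]$ of the tower together with the vector $g_p^{-1}e$. Arithmetic
subgroups of $G(F)$ are Zariski dense in $\mathrm{Res}_{F/\Q}G$, and $k\ne0$. Hence
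\begin{equation}\label{no invariants}
H^0(\overline X,\V)=H^2(\overline X,\V)=0 .
\end{equation}

The group $T(F)$ has two fixed points in $\C\smallsetminus\R$. Let $z_0$ be the one for which Shimura's reciprocity
law in the tower reads $\rec(t)[z_0,g]=[z_0,tg]$. Write $[g]$ for the CM point $[z_0,g]\in X(\overline F)$, and
$[g,e]$ for the class of $(z_0,g,e)$ in the stalk of $\V$ at $[g]$. Then
$$
[\delta g,\delta e]=[g,e]\quad(\delta\in T(F)),\qquad
\rec(t)[g,e]=[tg,t_pe]\quad(t\in\widehat K^\times).
$$
A \emph{cycle} is an element of $\bigoplus_{y\in X(\overline F)}\V_y$. Put $U_T=U\cap T(\widehat F)$ and
$\mathcal C=T(F)\backslash T(\widehat F)/U_T$, and define
$$
Y=\sum_{t\in\mathcal C}[t,e_0],\qquad Z=\sum_{t\in\mathcal C}\chi_0(t)^{-1}[t,e_1].
$$
The terms of $Z$ are well defined because $\chi_0\lambda$ is trivial on $K^\times$. By (\ref{algebraic}), the group
$\Gamma_K$ fixes $Y$ and acts on $Z$ through $\chi$. Both cycles have support
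$\Sigma_0=\{[t]:t\in\mathcal C\}$.

\begin{Def}
A compactly supported $U$-bi-invariant function $\varphi:G(\widehat F)\to\E$ is \emph{regular} if every $x$ in its
support satisfies $x_w\notin T(F_w)$, and $x_v\in U_v$ for all $v\mid p\fr$.
\end{Def}

A regular $\varphi$ acts on cycles and on cohomology through \'etale Hecke correspondences defined over $F$, with
$$
\varphi[g,e]=\sum_{x\in G(\widehat F)/U}\varphi(x)[gx,e].
$$
The cycle $\varphi Y$ is supported on the finite $\Gamma_K$-stable set
$$
\Sigma_\varphi=\{[tx]:t\in T(\widehat F),\ \varphi(x)\ne0\}.
$$
If $\varphi(x)\neq0$ then $x_w\notin T(F_w)U_w$, so $\Sigma_\varphi$ is disjoint from $\Sigma_0$.


\subsection{Reduction of CM points}


For an inert prime $v$ let $B'=B'(v)$ be the totally definite quaternion algebra over $F$ of reduced discriminant
$$
\fd_v=\begin{cases}v\fr&\text{if }v\ne\fr,\\ \co_F&\text{if }v=\fr,\end{cases}
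$$
and put $G'=B'^\times/F^\times$. The uniformization theorems recalled below provide an embedding $K\subset B'$ and an
identification $\widehat B'^v\cong\widehat B^v$ compatible with $K$, both independent of $U$. A superscript $v$ means
that the component at $v$ is omitted. Write $B'=K\oplus Kj'$ and define $\zeta$ on $G'$ as before. Let
$\co'\supset\co_K$ be the maximal order of $B'$ that agrees with $\co_B$ away from $v$. Since $K/F$ is unramified,
there is a fractional ideal $\fb$ of $K$ with
\begin{equation}\label{order}
\co'=\co_K\oplus\fb j',\qquad \nu(j')\Nm(\fb)=\fd_v .
\end{equation}

The next proposition collects the known facts that we need about integral models. For a prime $v$ let $\mathbf q_v$ be
the size of the residue field, and let $R$ be the ring of integers of the completed maximal unramified extension of
$F_v$. Given a regular model $\X$, a point $z$ rational over $\mathrm{Frac}(R)$, and a geometric point $y\ne z$, let
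$(z\cdot y)_v$ be the intersection number of their closures in $\X_R$ divided by the degree of $y$ over
$\mathrm{Frac}(R)$. By Shimura's reciprocity law, the points of $\Sigma_0$ are rational over $\mathrm{Frac}(R)$ when
$v\neq w$, and all CM points are when $v=\fr$.

\begin{Prop}\label{models}
Let $v\ne w$ be a prime of $F$.
\begin{enumerate}
\item
The curve $X$ has a regular proper model $\X$ over $\co_{F,v}$, smooth if $v\ne\fr$. Shrinking $U$ away from $v$ gives
finite \'etale covers of $\X$. In particular $\V$ extends to a lisse sheaf on $\X$ if $v\nmid p$.
\item
Suppose $v$ is split, and choose any embedding $\overline F\to\overline F_v$. There is a Borel subgroup $TN$ of
$G_{F_v}$ such that $[g]$ and $[g']$ have the same reduction only if $g'\in T(F)N(F_v)gU$.
\item
Suppose $v$ is inert. For $t\in T(\widehat F)$ and $[g]\ne[t]$,
$$
([t]\cdot[g])_v=\sum_{\gamma\in G'(F)}m_v(\gamma,g_v)\,\mathbf 1_{U^v}\big((t^{-1}\gamma g)^v\big).
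$$
Here $m_v(\gamma,x)=0$ unless $\ord_v(\nu(\gamma)\nu(x))$ is even. When it is even and $v\neq\fr$, let $i$ be the
distance from $U_v$ to $xU_v$ in the Bruhat--Tits tree. Then
$$
m_v(\gamma,x)=\begin{cases}
\frac12(\ord_v\zeta(\gamma)+1)&\text{if }i=0,\\[2pt]
\mathbf q_v^{1-i}/(\mathbf q_v+1)&\text{if }i>0 .
\end{cases}
$$
When it is even, $v=\fr$ and $x\in U_v$, we have $m_v(\gamma,x)=\frac12\max\{0,\ord_v\zeta(\gamma)\}$. The same formula
holds if $U$ is shrunk away from $v$.
\item
Suppose $v=\fr$, and let $\widehat\Omega_R$ be Drinfeld's formal upper half plane. The formal completion of $\X_R$ is
$$
G'(F)\backslash\big(\widehat\Omega_R\times\Z/2\Z\times G(\widehat F^v)/U^v\big),
$$
compatibly with change of level and Hecke correspondences away from $v$. Here $G'(F)$ acts freely, and acts on $\Z/2\Z$
through $\ord_v\circ\nu$.
\item
Suppose $v\mid p$. There are a finite extension $L/F_v$, a finite \'etale cover $\X'\to\X_{\co_L}$, an abelian scheme
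$f:\mathcal A\to\X'$ and an integer $m$ such that the pullback of $\V$ to $\X'_L$ is a direct summand of
$R^{2m}f_*\E(m)$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $v\ne\fr$ the models and their special fibers are described in \cite{Carayol}. For $v=\fr$ use the theorem of
\v Cerednik and Drinfeld \cite{BZ}. Parts (2) and (3) are in \cite[Section 5]{Zhang}, \cite[Chapter 8]{YZZ} and
\cite[Section 8]{YZ}; the multiplicities for $v\ne\fr$ come from Gross's theory of quasi-canonical lifts. Part (5) follows
from Carayol's comparison of $\X$ with a unitary Shimura curve of PEL type having the same adjoint group, with $\mathcal A$
a power of the universal abelian scheme; see \cite[Sections 4--6]{Carayol} and \cite[Sections 4--7]{Saito}.

These references treat the group $B^\times$ at small level. Our curves are quotients of theirs by finite groups, and these
act freely on the models. Indeed, by the description of the special fibers, the stabilizer of a point is a finite subgroup
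of $I^\times/F^\times$, with $I$ a CM extension of $F$ or a totally definite quaternion algebra, and it is conjugate to a
subgroup of the torsion free group $U_w$. So the statements descend to $X$.
\end{proof}

Suppose $v\nmid pw$. If $z$ and $y$ have the same reduction then $\V_z$ and $\V_y$ are both identified with the stalk at that
reduction. For $e\in\V_z$ and $e'\in\V_y$ put $(e\cdot e')_v=(z\cdot y)_v\langle e,e'\rangle$, understood to be zero if the
reductions differ. Extending bilinearly defines $(Z\cdot\varphi Y)_v$ for regular $\varphi$. This number is zero for almost
all $v$, since $\Sigma_0$ and $\Sigma_\varphi$ are disjoint. It is zero for all split $v$, as one sees from the component at
$w$ in Proposition \ref{models}(2). For inert $v$ we have
\begin{equation}\label{pairing}
([t,e]\cdot[g,e'])_v=\sum_{\gamma\in G'(F)}m_v(\gamma,g_v)\,\mathbf 1_{U^v}\big((t^{-1}\gamma g)^v\big)\,
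\langle e,\gamma e'\rangle .
\end{equation}
To see this, suppose $\gamma$ contributes to the sum in Proposition \ref{models}(3), and put $u=(t^{-1}\gamma g)^v\in U^v$.
The points $[z_0,tu]$ and $[z_0,g]$ then have the same reduction at every $p$-power level. In the trivializations of the
stalks given by these two points, $[t,e]$ and $[g,e']$ are the vectors $g_p^{-1}\gamma^{-1}e$ and $g_p^{-1}e'$. Their pairing
is $\langle e,\gamma e'\rangle$.


\subsection{Calculation of intersection numbers}\label{ss:calculation}


Let $h$ be a locally constant function on $F_w$ supported on $1+w\co_{F,w}$. For a totally positive $a\in\co_F$ prime to
$\fn$, define $\varphi_a=\prod\varphi_{a,v}$ as follows. If $v\ne w$ then $\varphi_{a,v}$ is the characteristic function of the
image in $G(F_v)$ of $\{x\in\co_{B,v}:\nu(x)\in a\co_{F,v}^\times\}$. At $w$ put
$$
\varphi_{a,w}(x)=\mathbf 1_{U_w^0}(x)\cdot\mathbf 1_{1+w\co_{F,w}}\big(a\zeta(x)\big)\cdot h\big(a-a\zeta(x)\big).
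$$
This function depends only on $a$ modulo a fixed power of $w$. We take $U_w$ small enough, depending on $h$, that all the
$\varphi_{a,w}$ are $U_w$-bi-invariant. Then the $\varphi_a$ are regular, and $\varphi_a(x^{-1})=\varphi_a(x)$.

For inert $v$ put $\mu_v(\alpha)=\frac12\ord_v(\alpha\fd_v)$.

\begin{Lem}\label{local sum}
Let $v$ be inert, let $\gamma\in G'(F)$ satisfy $\zeta(\gamma)\ne0,1$, and put $\alpha=a\zeta(\gamma)$. The sum
$$
\sum_{x\in G(F_v)/U_v}\varphi_{a,v}(x)\,m_v(\gamma,x)
$$
equals $\mu_v(\alpha)$ if $\gamma$ has a representative in $\co'_v$ with reduced norm in $a\co_{F,v}^\times$, and is zero
otherwise.
\end{Lem}

\begin{proof}
Suppose $v=\fr$. Then $a$ is a unit at $v$ and $\varphi_{a,v}=\mathbf 1_{U_v}$. By (\ref{order}) a representative exists if and
only if $\ord_v\nu(\gamma)$ is even and $\ord_v\zeta(\gamma)\ge0$. The claim is now the formula for $m_\fr$.

Suppose $v\ne\fr$, and put $n=\ord_v(a)$. The sum runs over the vertices at distance $i\le n$ with $i\equiv n\pmod2$. It
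vanishes unless $\ord_v\nu(\gamma)\equiv n\pmod 2$. As $B'_v$ is a division algebra, this is also the condition for a
representative to exist. Assume that it holds. By (\ref{order}), $\ord_v(\alpha)$ is odd and $\ord_v(a-\alpha)$ is even, so $n$
is the smaller of the two. There are $(\mathbf q_v+1)\mathbf q_v^{i-1}$ vertices at distance $i>0$, and together they contribute
$1$. If $n$ is odd then $n=\ord_v(\alpha)$ and the sum is $(n+1)/2$. If $n$ is even the sum is
$n/2+(\ord_v(\alpha)-n+1)/2$. Both values equal $\mu_v(\alpha)$.
\end{proof}

\begin{Prop}\label{intersection}
For each inert $v$ there is a constant $c_v\ne0$, independent of $a$, $h$ and $U$, such that
$$
a^k\,(Z\cdot\varphi_aY)_v=n_U^2\,c_v
\sum_{\substack{\alpha+\beta=a\\ \alpha\equiv1\ (w)}}
\alpha^{k/2}\mu_v(\alpha)\rho(\alpha\fd_v^{-1})\cdot h(\beta)\beta^{k/2}\rho(\beta\co_F).
$$
Here $\alpha$ and $\beta$ run over totally positive elements of $\co_F$, and $n_U$ is the index of $T(F_w)\cap U_w$ in
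$T(F_w)\cap U_w^0$.
\end{Prop}

\begin{proof}
Since $T(F_v)\subset U_v$, the elements of $\mathcal C$ have representatives that are trivial at $v$. By (\ref{pairing}) and the
symmetry of $\varphi_a$,
$$
(Z\cdot\varphi_aY)_v=\sum_{t,s\in\mathcal C}\ \sum_{\gamma\in G'(F)}
\chi_0(t)^{-1}\langle e_1,\gamma e_0\rangle\,\varphi_a^v(t^{-1}\gamma s)
\sum_{x\in G(F_v)/U_v}\varphi_{a,v}(x)m_v(\gamma,x).
$$
Because of the factor at $w$, only those $\gamma$ with $\zeta(\gamma)\ne0,1$ contribute. The group $T(F)\times T(F)$ acts freely on
the set of such $\gamma$, and by Hilbert's Theorem 90 its orbits are the fibers of $\zeta$. Put
$$
\alpha=a\zeta(\gamma),\qquad\beta=a-\alpha .
$$
These are totally positive, as $B'$ is totally definite. Unfolding the sum and applying Lemma \ref{local sum} gives
\begin{equation}\label{unfolded}
(Z\cdot\varphi_aY)_v=n_U^2\sum_\gamma\mathbf 1_{1+w\co_{F,w}}(\alpha)\,h(\beta)\,\mu_v(\alpha)\,
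\langle e_1,\gamma e_0\rangle\,O(\gamma).
\end{equation}
Here $\gamma$ runs over representatives of the orbits, and $O(\gamma)=\sum\chi_0(t)^{-1}$ is summed over the pairs
$$
(t,s)\in\big(\widehat K^\times/\widehat F^\times\widehat\co_K^\times\big)^2
$$
for which $t^{-1}\gamma s$ has a representative in $\widehat\co'$ with reduced norm in $a\widehat\co_F^\times$.

Represent $\gamma$ by $\gamma_1+\gamma_2j'\in B'$. Consider first all pairs $(t,s)$ for which there is a $u\in\widehat F^\times$ with
$\nu(ut^{-1}\gamma s)\in a\widehat\co_F^\times$. To such a pair attach the fractional ideals
$$
\fa_1=(u\gamma_1s/t),\qquad\fa_2=(u\gamma_2\bar s/t)\,\fb^{-1}.
$$
By (\ref{order}) they satisfy $\Nm(\fa_1)=\beta\co_F$ and $\Nm(\fa_2)=\alpha\fd_v^{-1}$. We claim that every pair of fractional
ideals with these norms arises exactly once. This may be checked one prime at a time. At an inert prime $t$ and $s$ are trivial, and
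$u$ exists if and only if $a/\nu(\gamma)$ has even valuation. This holds if and only if $\beta$ and $\alpha\fd_v^{-1}$ have even
valuations. At a split prime $\mathfrak L\overline{\mathfrak L}$ take $t$ and $s$ to be units at $\overline{\mathfrak L}$. Any
prescribed valuations of $\fa_1$ and $\fa_2$ at $\overline{\mathfrak L}$ are obtained from unique valuations of $u$ and $s$, and the
norm condition then determines that of $t$. This proves the claim. Moreover, $ut^{-1}\gamma s$ lies in $\widehat\co'$ exactly when
$\fa_1$ and $\fa_2$ are integral.

We have
$$
\fa_1\fa_2\fb=(\gamma_1\gamma_2)\cdot(a/\nu(\gamma))\cdot(\bar t/t),
$$
and $a/\nu(\gamma)$ is totally positive. Since $\chi_0(t)^{-1}=\psi(\bar t/t)$, it follows from (\ref{psi}) that
$$
O(\gamma)=\psi(\fb)\left(\frac{|\gamma_1\gamma_2|}{\bar\gamma_1\bar\gamma_2}\right)^k
\rho(\beta\co_F)\,\rho(\alpha\fd_v^{-1}).
$$
As $j'\in K_p^\times j$, formula (\ref{matrix coefficient}) shows that $\langle e_1,\gamma e_0\rangle$ is a nonzero constant times
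$(\bar\gamma_1\bar\gamma_2/\nu(\gamma))^k$. Also
$$
\big(|\gamma_1\gamma_2|/\nu(\gamma)\big)^k=\nu(j')^{-k/2}(\alpha\beta)^{k/2}a^{-k}.
$$
Therefore
$$
a^k\langle e_1,\gamma e_0\rangle\,O(\gamma)=c_v\,(\alpha\beta)^{k/2}\rho(\beta\co_F)\,\rho(\alpha\fd_v^{-1})
$$
with $c_v\ne0$ depending only on $v$.

It remains to see that every totally positive pair with $\alpha+\beta=a$ and $\rho(\beta\co_F)\rho(\alpha\fd_v^{-1})\ne0$ occurs in
(\ref{unfolded}). For such a pair $\alpha/(\beta\nu(j'))$ is totally positive and generates the norm of an ideal. As $K/F$ is
unramified, it is a norm everywhere locally, and so equals $\Nm(\gamma_2)$ for some $\gamma_2\in K$. Take $\gamma=1+\gamma_2j'$.
\end{proof}


\subsection{Galois cohomology classes}


Put
$$
H=H^1(\overline X,\V),\qquad M=\bigoplus_CH^0(C,\V),
$$
where $C$ runs over the irreducible components of the geometric special fiber of $\X$ at $\fr$. By Proposition \ref{models}(4) each
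$C$ is a projective line on which $\V$ is constant. If $\mathcal T$ is the set of vertices of the tree of $G'(F_\fr)$, then $M$ is the
space of $G'(F)$-equivariant functions
\begin{equation}\label{tree}
\mathcal T\times\Z/2\Z\times G(\widehat F^\fr)/U^\fr\longrightarrow W .
\end{equation}
The Hecke operators away from $\fr$ act on $H$ and on $M$.

Throughout this subsection $\varphi$ is a regular function that annihilates $H$ and $M$. Put $D=\varphi Y$ and
$X^\circ=X_K\smallsetminus\Sigma_\varphi$. By (\ref{no invariants}) there is an exact residue sequence
$$
0\to H(1)\to H^1(\overline X\smallsetminus\Sigma_0,\V(1))\to\bigoplus_{y\in\Sigma_0}\V_y\to0 .
$$
Lift $Y$ to the middle term and apply $\varphi$. The result is a class $\omega\in H^1(\overline X{}^\circ,\V(1))$ with residue $D$. It
does not depend on the lift, because $\varphi H=0$, and so it is fixed by $\Gamma_K$. Since $H^0(\overline X{}^\circ,\V)=0$, the
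inflation-restriction sequence shows that $\omega$ comes from a unique class in $H^1(X^\circ,\V(1))$, again denoted $\omega$.

Restricting $\omega$ to the finite $K$-scheme $\Sigma_0$ gives an element of $H^1(K,\bigoplus_{z\in\Sigma_0}\V_z(1))$. Pairing it with
$Z$ we obtain
$$
\kappa_\varphi\in H^1(K,\chi^{-1}(1)).
$$

\begin{Prop}\label{away from p}
Let $v\nmid pw$, and let $I\subset\Gamma_K$ be the inertia group determined by an embedding $\overline F\to\overline F_v$. The
restriction of $\kappa_\varphi$ to $H^1(I,\E(1))=\E$ is $(Z\cdot D)_v$. In particular $\kappa_\varphi$ is unramified above $v$ if $v$
is split.
\end{Prop}

\begin{proof}
View $\omega$ as a class on the complement in $\X_R$ of the special fiber and the closure of $\Sigma_\varphi$. Its residues along the
horizontal divisors are the coefficients of $D$. Along each component $C$ of the special fiber it has a residue $m_C$, which lies in
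$H^0(C,\V)$ because $C$ is smooth.

The strictly Henselian local ring of $\X_R$ at a closed point is factorial, its units are $p$-divisible, and $\V$ is constant on it.
So on this local ring Kummer theory gives
\begin{equation}\label{kummer}
\omega=\sum_i(f_i)\otimes\mathrm{res}_i(\omega).
\end{equation}
Here the $f_i$ are equations for the removed prime divisors through the point, $(f_i)$ is the Kummer class, and
$\mathrm{res}_i(\omega)$ is the corresponding residue. If all $m_C$ vanish, the proposition follows by pulling (\ref{kummer}) back along
the sections in $\Sigma_0$.

By proper base change and (\ref{no invariants}), $\V$ has no nonzero section on any connected component of the special fiber. If
$v\ne\fr$ then each $C$ is such a component, so $m_C=0$.

Now let $v=\fr$. By (\ref{kummer}), the boundary of $\omega$ in cohomology with supports is the cycle class of the divisor with
coefficients $\overline D+\sum m_CC$, where $\overline D$ is the closure of $D$. Hence this divisor has class zero in
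$H^2(\X_R,\V(1))$. Pull the class back to a component $C$ and take its degree. The points of $D$ extend to sections, which meet the
special fiber transversally at smooth points, and the self-intersection of $C$ is minus the number of nodes on it. We find
$$
\mathrm{sp}(D)_C+\sum_{C'}(m_{C'}-m_C)=0 .
$$
The sum has one term for each node of $C$, with $C'$ the other component through the node, and $\mathrm{sp}(D)_C$ is the sum of the
coefficients of the points of $D$ that reduce to $C$. The map $\mathrm{sp}$ from cycles supported on CM points to $M$ commutes with the
Hecke operators away from $\fr$. Thus $\mathrm{sp}(D)=\varphi\,\mathrm{sp}(Y)=0$.

It follows that $m=(m_C)$, viewed as a function (\ref{tree}), is harmonic on each copy of the tree. Since $B'$ is totally definite, the
complex vector space $W$ has a positive definite Hermitian form invariant under $G'(F)$. There are finitely many components, so $\|m\|$
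attains a maximum. By strict convexity, $m$ is constant on a tree on which the maximum is attained. This constant is a section of $\V$
on a connected component of the special fiber, and is therefore zero. Hence $m=0$.
\end{proof}

\begin{Prop}\label{at p}
The class $\kappa_\varphi$ lies in $H^1_f(K_u,\chi^{-1}(1))$ for every place $u\mid p$ of $K$.
\end{Prop}

\begin{proof}
Let $\iota:X^\circ\smallsetminus\Sigma_0\to X^\circ$ be the inclusion, and consider the exact sequence of Galois representations
$$
0\to\bigoplus_{z\in\Sigma_0}\V_z(1)\to H^1(\overline X{}^\circ,\iota_!\V(1))\to H^1(\overline X{}^\circ,\V(1))\to0 .
$$
Up to sign, the restriction of $\omega$ to $\Sigma_0$ is the image of the invariant vector $\omega$ under the connecting homomorphism.
Membership in $H^1_f$ can be tested over a finite extension of $K_u$. So it suffices to prove that $H^1(\overline X{}^\circ,\iota_!\V)$
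is potentially crystalline at $u$.

The prime $v$ below $u$ is split. Every point of $\Sigma_0\cup\Sigma_\varphi$ has the form $[g]$ with $g_v\in T(F_v)U_v$, and
$T(F_v)\cap N(F_v)U_v\subset U_v$. By Proposition \ref{models}(2) these points have distinct reductions. Replace $\X$ by the cover $\X'$
of Proposition \ref{models}(5), and the two sets by their preimages. The original cohomology group is a direct summand of the new one.
After enlarging $L$, the closure of $\Sigma_0\cup\Sigma_\varphi$ is a disjoint union of sections over $\co_L$.

Let $\mathcal P$ be the blow-up of $\X\times\mathbb P^1$ along the sections $\Sigma_0\times\{0\}$. Remove from $\mathcal P$ the strict
transform of $\X\times\{0\}$ and the divisors $\X\times\{\infty\}$ and $\Sigma_\varphi\times\mathbb P^1$. Together these form a relative
simple normal crossing divisor. Let $P$ be the generic fiber of what remains, and $\pi:P\to X^\circ$ the projection. Away from $\Sigma_0$
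the map $\pi$ is a trivial $\mathbb G_m$-bundle. Near a point of $\Sigma_0$ it is the map $(x,y)\mapsto xy$, and the set
$\{|xy|<\epsilon\}\subset\C^2$ is contractible. Hence, geometrically,
$$
\pi_*\E=\E,\qquad R^1\pi_*\E=\iota_!\E(-1),\qquad R^i\pi_*\E=0\quad(i>1).
$$
As $H^2(\overline X{}^\circ,\V)=0$, we obtain
$$
H^1(\overline X{}^\circ,\iota_!\V)(-1)\cong H^2(\overline P,\pi^*\V).
$$
The Leray spectral sequence of an abelian scheme degenerates. So the right side is, up to a Tate twist, a subquotient of the cohomology
with constant coefficients of $\overline P\times_\X\mathcal A$. This variety is the geometric generic fiber of the complement of a
relative simple normal crossing divisor in the smooth proper $\co_L$-scheme $\mathcal P\times_\X\mathcal A$. The compactly supported
cohomology of such a variety is crystalline \cite{Faltings,Niziol}, and by Poincar\'e duality so is its cohomology.
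\end{proof}


\subsection{The reciprocity law}


\begin{Thm}\label{reciprocity}
If $\varphi$ is regular and annihilates $H$ and $M$, then
$$
\sum_{v\ \mathrm{inert}}\ell_v\,(Z\cdot\varphi Y)_v=0 .
$$
\end{Thm}

\begin{proof}
By global class field theory the local invariants of $\xi\cup\kappa_\varphi$ have sum zero. The local groups $H^1_f$ for $\chi$ and
$\chi^{-1}(1)$ annihilate each other \cite[Proposition 3.8]{BK}. By Propositions \ref{away from p} and \ref{at p}, there is therefore no
contribution from the places above $p$ or above a split prime other than $w$. If $u\mid w$ then $H^1_f(K_u,\chi)=0$, since $\chi$ is
nontrivial on $\Gamma_{K_u}$. At an inert prime $v$ we are pairing an unramified homomorphism with a Kummer class. By Proposition
\ref{away from p} the invariant is $\ell_v\,(Z\cdot\varphi Y)_v$, up to a sign independent of $v$.
\end{proof}


\section{Hilbert modular forms}


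For $l\in\Z^\Phi$ let $\mathcal M_l$ be the space of holomorphic Hilbert modular forms of weight $l$ for arbitrary congruence subgroups of
$\SL_2(F)$, and let $\mathcal S_l$ be the subspace of cusp forms. These are functions of $\tau\in\mathbb H^d$, with $\mathbb H$ the upper
half plane, and have Fourier expansions in $q^a=\exp(2\pi i\sum\sigma(a)\tau_\sigma)$.


\subsection{The generating series}


We will use three standard constructions of modular forms.

\begin{Lem}\label{standard}\
\begin{enumerate}
\item
If $\sum_{a\in\co_F}c(a)q^a$ lies in $\mathcal S_l$, and $\epsilon$ is a function on a finite quotient ring of $\co_F$, then
$\sum\epsilon(a)c(a)q^a$ lies in $\mathcal S_l$.
\item
For every nonzero ideal $\fd\subset\co_F$, the series $\sum_{\beta\gg0}\beta^{k/2}\rho(\beta\fd^{-1})q^\beta$ lies in $\mathcal S_{k+1}$.
\item
Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2$ over $F$, holomorphic of weight $2k+2$ and unramified away from $\fn$.
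Let $\lambda_\pi(a)$ be the eigenvalue of $\prod_{v\nmid\fn}\varphi_{a,v}$ on its spherical vectors. Then $\sum a^k\lambda_\pi(a)q^a$, summed
over the totally positive $a\in\co_F$ prime to $\fn$, lies in $\mathcal S_{2k+2}$.
\end{enumerate}
\end{Lem}

\begin{proof}
The series in (1) is a finite linear combination of translates of the given form by elements of $F$.

For (2), write the integral ideals in a given class as $\fa=x\mathfrak c^{-1}$ with $x\in\mathfrak c$. The condition
$\Nm(\fa)=\beta\fd^{-1}$ says that $\beta=u\Nm(x)$ for a totally positive generator $u$ of $\fd\Nm(\mathfrak c)^{-1}$. There are finitely
many such $u$ modulo $\Nm(\co_K^\times)$. By (\ref{psi}) our series is thus a finite linear combination of the theta series
$\sum_{x\in\mathfrak c}\bar x^kq^{u\Nm(x)}$. These have weight $k+1$, and are cuspidal because the harmonic polynomial $\bar x^k$ is not
constant.

For (3), use the Whittaker expansion of a vector of $\pi$ \cite{JL}. At a prime dividing $\fn$ choose the function
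$\mathbf 1_{\co_{F,v}^\times}$ in the Kirillov model. At the other primes choose the spherical vector, translated to compensate for the
different. The finite places then contribute $\lambda_\pi(a)/\mathrm{N}_{F/\Q}(a)$, and the holomorphic vector at infinity contributes
$a^{k+1}q^a$.
\end{proof}

For totally positive $\alpha\in\co_F$ define
\begin{equation}\label{A}
A(\alpha)=\alpha^{k/2}\sum_{v\text{ inert}}c_v\,\ell_v\,\mu_v(\alpha)\,\rho(\alpha\fd_v^{-1}).
\end{equation}
If $\rho(\alpha\fd_v^{-1})\ne0$, then $\fd_v$ is the product of the inert primes dividing $\alpha$ to odd order. So at most one term of the
sum is nonzero.

\begin{Prop}\label{product}
For every locally constant function $h$ on $F_w$ supported on $1+w\co_{F,w}$, the formal series
$$
\sum_{\substack{\alpha\equiv1\ (w)\\ \alpha+\beta\ \mathrm{prime\ to}\ \fn}}
A(\alpha)\cdot h(\beta)\beta^{k/2}\rho(\beta\co_F)\cdot q^{\alpha+\beta},
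$$
summed over totally positive $\alpha,\beta\in\co_F$, lies in $\mathcal S_{2k+2}$.
\end{Prop}

\begin{proof}
Choose $U$ and $\varphi_a$ as in Section \ref{ss:calculation}. On the span of the $\varphi_a$ define the linear functional
$$
\Lambda(\varphi)=\sum_{v\text{ inert}}\ell_v\,(Z\cdot\varphi Y)_v .
$$
By Proposition \ref{intersection} the series in question is $n_U^{-2}\sum a^k\Lambda(\varphi_a)q^a$. By Theorem \ref{reciprocity}, $\Lambda$
is the pullback of a linear functional on $\End(H\oplus M)$.

Matsushima's formula expresses $H$ in terms of automorphic forms on $G$, and (\ref{tree}) expresses $M$ in terms of automorphic forms on
$G'$. No one-dimensional representations occur, because $k\ne0$. By the Jacquet--Langlands correspondence \cite{JL}, $H\oplus M$ is therefore
a finite direct sum of Hecke modules $(\pi_f^\fr)^{U^\fr}$ with $\pi$ as in Lemma \ref{standard}(3). On such a summand $\varphi_a$ acts as
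$\lambda_\pi(a)\pi_w(\varphi_{a,w})$. It follows that
$$
\Lambda(\varphi_a)=\sum_\pi\epsilon_\pi(a)\lambda_\pi(a),
$$
where $\epsilon_\pi(a)$ depends only on $a$ modulo a power of $w$. Now apply parts (1) and (3) of Lemma \ref{standard}.
\end{proof}


\subsection{Division by theta series}


Let $\mathcal R$ be the ring of formal series $\sum c(a)q^a$ in which $a$ runs over $0$ and the totally positive elements of some fractional
ideal. It contains every $\mathcal M_l$. It is an integral domain, as one sees by ordering the exponents first by trace and then by one real
embedding. Let $\mathcal D=\bigcup_nw^{-n}$, a subgroup of $F$ that is dense in $\R^d$.

\begin{Lem}\label{division}
Let $\theta_1,\dots,\theta_n\in\mathcal M_l$ be linearly independent, and let $g_1,\dots,g_n\in\mathcal R$. If
$\sum_i\theta_i(\tau+b)\,g_i$ lies in $\mathcal M_{2l}$ for every $b\in\mathcal D$, then every $g_i$ lies in $\mathcal M_l$.
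\end{Lem}

\begin{proof}
Fix $\tau_0\in\mathbb H^d$. The vectors $(\theta_i(\tau_0+b))_i$ with $b\in\mathcal D$ span $\C^n$. Otherwise a nontrivial combination of the
$\theta_i$ would vanish on $\tau_0+\R^d$, and hence identically. So there are $b_1,\dots,b_n\in\mathcal D$ for which
$$
\Delta(\tau)=\det\big(\theta_i(\tau+b_j)\big)\in\mathcal M_{nl}
$$
is nonzero at $\tau_0$. By Cramer's rule the series $\Delta_i=\Delta g_i$ lies in $\mathcal M_{(n+1)l}$.

If $\Delta'$ and $\Delta_i'$ arise from other choices, then $\Delta_i\Delta'=\Delta'_i\Delta$. The meromorphic function $\Delta_i/\Delta$ is
thus independent of all choices. It is holomorphic at the arbitrary point $\tau_0$, and it transforms with weight $l$ under a congruence
subgroup. Since $d\ge2$, Koecher's principle shows that it lies in $\mathcal M_l$. Its Fourier expansion is $g_i$, because $\mathcal R$ is a
domain.
\end{proof}

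Let $\mathcal I$ be the set of totally positive $\alpha\in\co_F$ such that $\alpha\equiv1\pmod w$ and $\alpha+1$ is prime to $\fn$.

\begin{Thm}\label{modularity}
The formal series $\Xi=\sum_{\alpha\in\mathcal I}A(\alpha)q^\alpha$ lies in $\mathcal M_{k+1}$.
\end{Thm}

\begin{proof}
For each $x\in\co_F/\fn$ with $x\equiv1\pmod w$ put
$$
\theta_x=\sum_{\beta\equiv x\ (\fn)}\beta^{k/2}\rho(\beta\co_F)q^\beta,\qquad
\Xi_x=\sum_{\substack{\alpha\equiv1\ (w)\\ \alpha+x\text{ prime to }\fn}}A(\alpha)q^\alpha .
$$
By Lemma \ref{standard}, $\theta_x\in\mathcal S_{k+1}$. If $b\in\mathcal D$, the function
$\beta\mapsto\exp(2\pi i\,\mathrm{Tr}_{F/\Q}(b\beta))$ on $\co_F$ depends only on $\beta$ modulo a power of $w$. Let $h$ be the function that it
induces on $1+w\co_{F,w}$. Proposition \ref{product} then says that
$$
\sum_x\theta_x(\tau+b)\,\Xi_x\in\mathcal S_{2k+2}.
$$
Rewrite the tensor $\sum_x\theta_x\otimes\Xi_x\in\mathcal S_{k+1}\otimes_\C\mathcal R$ with linearly independent first factors. Lemma
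\ref{division} shows that it lies in $\mathcal S_{k+1}\otimes_\C\mathcal M_{k+1}$. Taking the coefficient of $q^1$ in the first factor gives
$\Xi=\Xi_1\in\mathcal M_{k+1}$.
\end{proof}


\subsection{Proof of Theorem \ref{main}}\label{ss:proof}


By strong approximation, the action of $\SL_2(F)$ on $\mathcal M_l$ extends to a smooth action of $\SL_2(\widehat F)$. For a prime $v$ let $P_v$
be the operator that retains the Fourier coefficients with $\ord_v(a)=1$ and discards the others. It is given by integrating the action of the
upper triangular unipotent subgroup of $\SL_2(F_v)$ against a compactly supported function, namely the Fourier transform of the characteristic
function of $\{a\in F_v:\ord_v(a)=1\}$.

\begin{Lem}\label{semisimple}
Let $f\in\mathcal M_l$ and let $Q$ be a set of primes of $F$. Suppose that $P_vf$ is cuspidal for all $v\in Q$, and that $P_vP_{v'}f=0$ for all
distinct $v,v'\in Q$. Then $P_vf=0$ for all but finitely many $v\in Q$.
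\end{Lem}

\begin{proof}
The Petersson product defines an equivariant projection $\mathcal M_l\to\mathcal S_l$. It commutes with $P_v$ and fixes $P_vf$ for $v\in Q$, so we
may assume that $f$ is cuspidal. The representation $\mathcal S_l$ is admissible and unitarizable, and hence is a direct sum of irreducible
representations. Write $f=f_1+\dots+f_n$ with the $f_i$ in distinct summands. Then $P_vP_{v'}f_i=0$ for every $i$.

Remove finitely many primes from $Q$, so that each $f_i$ is fixed by $\SL_2(\co_{F,v})$ for all $v\in Q$. An irreducible admissible representation
of $\SL_2(\widehat F)$ is a tensor product of local representations, and in each of these the vectors fixed by $\SL_2(\co_{F,v})$ form a space of
dimension at most one. So for distinct $v,v'\in Q$ we can write $f_i=x_v\otimes x_{v'}\otimes x$, and
$$
0=P_vP_{v'}f_i=P_vx_v\otimes P_{v'}x_{v'}\otimes x .
$$
Thus $P_vf_i=0$ or $P_{v'}f_i=0$. For each $i$ there is therefore at most one $v\in Q$ with $P_vf_i\ne0$.
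\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{base change} we may assume Hypothesis \ref{hyp}. Let $Q$ be the set of inert primes other than $\fr$. If $v\in Q$ and
$\ord_v(\alpha)=1$, then only the term indexed by $v$ can contribute to (\ref{A}), and $\mu_v(\alpha)=1$. Hence $P_vP_{v'}\Xi=0$ for distinct
$v,v'\in Q$, and
\begin{equation}\label{projection}
P_v\Xi=c_v\,\ell_v\sum_{\substack{\alpha\in\mathcal I\\ \ord_v(\alpha)=1}}\alpha^{k/2}\rho(\alpha\fd_v^{-1})\,q^\alpha .
\end{equation}
This is a cusp form by Lemma \ref{standard}. By Theorem \ref{modularity} and Lemma \ref{semisimple}, it vanishes for all but finitely many
$v\in Q$.

We claim that the sum in (\ref{projection}) is nonzero for every $v\in Q$. Consider the primes $\mathfrak l$ of $F$ for which $v\fr\mathfrak l$
has a totally positive generator $\alpha$ with $\alpha\equiv1\pmod w$, and with $\alpha\not\equiv0,-1$ modulo each prime above $p$. These
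congruences can be satisfied, by Hypothesis \ref{hyp}(1). So the set of such $\mathfrak l$ contains the primes in a narrow ray class, and has
positive density. The generator $\alpha$ lies in $\mathcal I$.

The quadratic character of $K/F$ factors through the narrow class group, and takes the value $-1$ on $v$ and on $\fr$. Hence $\mathfrak l$
splits, say as $\mathfrak L\overline{\mathfrak L}$. In particular $\ord_v(\alpha)=1$, and
$$
\rho(\alpha\fd_v^{-1})=\rho(\mathfrak l)=\psi(\overline{\mathfrak L})\big(1+\chi_0(\mathfrak L)\big).
$$
Since $\chi$ has infinite image, the Chebotarev density theorem shows that $\chi_0(\mathfrak L)=-1$ only for a set of primes of density zero.
This proves the claim.

As $c_v\ne0$, we conclude that $\ell_v=0$ for all but finitely many inert $v$. By Lemma \ref{chebotarev} the class of $\xi$ is zero.
\end{proof}


\subsection{Proofs of Theorem \ref{dual} and Corollary \ref{motives}}


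We no longer assume Hypothesis \ref{hyp}.

\begin{proof}[Proof of Theorem \ref{dual}]
Neither $\chi$ nor $\chi^{-1}(1)$ is trivial. Poitou--Tate duality \cite[Chapter II]{FPR} therefore gives
$$
\dim H^1_f(K,\chi)-\dim H^1_f(K,\chi^{-1}(1))
=\sum_{u\mid p}\dim\big(D_{\mathrm{dR}}(\chi|_{\Gamma_{K_u}})/\mathrm{Fil}^0\big)-d ,
$$
where the last term comes from the $d$ complex places. Each pair $\{\sigma,\bar\sigma\}$ with $n_\sigma\ne0$ contributes $1$ to the sum, and the
other pairs contribute $0$. The right side is thus $-r(\chi)$, and the first equality follows from Theorem \ref{main}.

The completed $L$-function is $\prod_{\sigma\in\Phi}\Gamma_\C(s+k_\sigma)\cdot L(\chi,s)$, where $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. It is finite
and nonzero at $s=0$, by the functional equation and the fact that $L(\chi^{-1},s)$ is finite and nonzero at $s=1$. The gamma factors have a pole
of total order $r(\chi)$ at $s=0$. This proves the second equality.
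\end{proof}

\begin{proof}[Proof of Corollary \ref{motives}]
In each case there is a CM field $K\supset L_0$ over which $V\otimes\E$ is a direct sum of algebraic characters $\chi$ of weight zero. In (2) these
characters are $1$, $1$, $\mu/\mu^c$ and $\mu^c/\mu$. In (1) take a CM field containing $L_0$, the reflex fields of the abelian varieties, and the
$n$-th roots of unity for each degree $n$ of a Fermat factor. The endomorphisms of the abelian varieties are then defined over $K$
\cite[Section 8.5]{Shimura}, so their Tate modules are sums of algebraic characters by the main theorem of complex multiplication. The cohomology
of the Fermat hypersurfaces is a sum of Tate twists and Jacobi sum characters \cite{Weil}.

The extension $LK/K$ is abelian. Restriction and Shapiro's lemma give
$$
H^1_f(L,V\otimes\E)\hookrightarrow H^1_f(LK,V\otimes\E)=\bigoplus_\chi\bigoplus_\epsilon H^1_f(K,\chi\epsilon),
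$$
where $\epsilon$ runs over the characters of $\mathrm{Gal}(LK/K)$. Every summand vanishes by Theorem \ref{main}.
\end{proof}


\end{document}
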